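\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\DD}{\mathfrak D}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
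\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Stable birational types of moduli spaces]{Division algebras and the
maximal variation of stable birational types of moduli spaces of vector
bundles on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H60, 14E08; Secondary 14G22, 16K20}
\keywords{Vector bundles, Stable birational type, Torelli problem}

\begin{document}

\begin{abstract}
The moduli space of vector bundles with fixed determinant on a curve is
rational if the rank and the degree are coprime. We prove that the opposite
extreme occurs if their greatest common divisor is a prime $p$ and the genus
$g$ is large: the stable birational type of the moduli space determines a very
general curve up to countably many possibilities, and so depends on all $3g-3$
moduli. This applies in particular to bundles of rank $2$ with trivial
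determinant. The proof studies $p$-adic points over which the forgetful map from
the parabolic moduli space has no section. These points constrain the monodromy
on the $p$-torsion of the Jacobian along any family of constant stable
birational type, and we conclude by a theorem of Farb, Kisin and Wolfson.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: the birational types of moduli spaces}

For a smooth complex projective curve $C$ of genus $g\ge2$, let $\SU_C(r,d)$ be
the moduli space of semistable bundles of rank $r$ with a fixed determinant of
degree $d$. For $g\ge 3$ and $r\ge2$ this variety determines $C$ \cite{KP}. Its
function field may remember much less. King and Schofield \cite{KS} proved that
$\SU_C(r,d)$ is birational to the product of $\SU_C(\gcd(r,d),0)$ with an affine
space. In the coprime case it is therefore rational, and the curve is forgotten
entirely.

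This reduces the birational classification to the singular spaces $\SU_C(r,0)$.
In genus $2$ one has $\SU_C(2,0)\cong\PP^3$ \cite{NR}, and the expectation that
$\SU_C(2,0)$ is rational in every genus goes back to Newstead and Tyurin. It is
consistent with the vanishing of the Brauer group of a desingularization
\cite{BHH}, and with the semiorthogonal decomposition found by Sink and Tevelev
\cite{ST}.

We show that, for $p$ prime and $g$ large, the stable birational type of
$\SU_C(p,0)$ has as many moduli as the curve itself. A very general curve shares
this type with only countably many curves of the same genus
(Theorem~\ref{thm:main}).

The study of the variation of stable birational types was begun by Shinder
\cite{Sh} and Schreieder \cite{Sch}, who proved that the type is not constant in
certain families of Fano hypersurfaces. Voisin \cite{Vo} has separated the
stable birational types of certain Fano threefolds by means of their
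intermediate Jacobians. For moduli of bundles the intermediate Jacobian cannot
suffice: it recovers $C$ also in the coprime case, where the variety is
rational.

Our starting point is the forgetful map $\pi$ from the moduli space of bundles
with a line in one fiber. Felisetti, Szenes and Trapeznikova \cite{FST} apply
the Decomposition Theorem to $\pi$, and use the Hecke correspondence to express
the intersection cohomology in degree $0$ through the cohomology in degree $1$.
From the birational point of view, the source of $\pi$ is rational, and its
generic fiber is the Severi--Brauer variety of a division algebra. Rational
cohomology does not see this algebra. We study it at $p$-adic points where its
residue algebra is a purely inseparable field.

Several ingredients are borrowed. The use of inseparability modulo $p$ against
rationality is due to Koll\'ar \cite{Ko95}, and was adapted to stable
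rationality by Totaro \cite{To}. We follow a rational curve through its
successive reductions as in the specialization of $R$-equivalence \cite{Ko04}.
Division algebras with inseparable residue fields were studied by Saltman
\cite{Sa}, and the equations we find define wound unipotent groups, for which
see \cite{Oe}. Our local coordinates are a form of the noncommutative Jacobian
of \cite{Kap,PT}. The last step rests on the incompressibility of congruence
covers, proved by Farb, Kisin and Wolfson \cite{FKW}.

Here is the plan of the paper.
\begin{itemize}
\item \S\ref{sec:results} fixes the notation, states the results and outlines
the argument.
\item \S\ref{sec:rank2} explains the mechanism for $p=2$.
\item \S\ref{sec:wild} describes the moduli space near its wild $p$-adic points.
\item \S\ref{sec:nocurve} contains the key degree estimate, which shows that
rational curves cannot leave a certain class of wild points.
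\item \S\ref{sec:construct} constructs points of this class.
\item \S\ref{sec:monodromy} and \S\ref{sec:final} deduce the two main theorems.
\end{itemize}
Two auxiliary statements are proved in Appendix~\ref{sec:app}.

\section{The parabolic map and statement of the main results}
\label{sec:results}

\subsection{The algebra of a stable point}
Fix a prime $p$. Let $C$ be a curve over an algebraically closed field $k$ of
characteristic $0$, with Jacobian $J$, and let $x_0\in C(k)$. We write
$M=\SU_C(p,0)$ for the moduli space with trivial determinant, and $M^\st$ for
its stable locus. The group $J[p]$ acts on $M$ by tensor product.

A universal bundle $E$ exists \'etale locally on $M^\st$. The bundles
$\mathcal End(E_{x_0})$ and $\mathcal Hom(E_{x_0},E)$ exist globally. Thus a
point $y\in M^\st(K)$, with $K\supset k$ any field, determines a central simple
$K$-algebra $D_y$ of degree $p$, and a locally free right
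$D_y\otimes\OO_{C_K}$-module $\mathcal E_y$ of rank one. Over a field where
$D_y$ becomes $\operatorname{End}(V)$, the bundle corresponding to $y$ is
$\mathcal E_y\otimes_{D_y}V$. We call $y$ \emph{split} if $D_y$ is split.

A morphism $\varphi$ from $\PP^1_K$ is said to \emph{join} $\varphi(0)$ to
$\varphi(\infty)$.

\begin{lemma}\label{lem:split}
There is a dense open subset $M^\circ\subset M^\st$ such that, for every field
$K\supset k$, any two split points of $M^\circ(K)$ are joined by a morphism
$\PP^1_K\to M$.
\end{lemma}

\begin{proof}
Let $\pi\colon P\to M$ be the forgetful map of \cite[\S4.3]{FST}, restricted to
trivial determinant. Over $M^\st$, the space $P$ parametrizes lines in
$E_{x_0}$, so $\pi^{-1}(y)$ is the Severi--Brauer variety of $D_y$. The Hecke
correspondence makes $P$ the projectivization of a vector bundle on
$\SU_C(p,1)$. Hence $P$ is rational \cite{KS,BY}.

Choose a dense open $P^\circ\subset\pi^{-1}(M^\st)$ isomorphic to an open subset
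of an affine space, and put $M^\circ=\pi(P^\circ)$. A split point of
$M^\circ(K)$ lifts to $P^\circ(K)$, and two such lifts lie on a line.
\end{proof}

\subsection{Valued fields and a Lubin--Tate group}
From now on, $k$ is a complete algebraically closed non-archimedean field of
characteristic $0$, with residue field $\overline{\F}_p$ and value group
$\mathbb R_{>0}$. A \emph{valued field} is a complete valued extension $K$ of
$k$. We denote its valuation ring by $\OO_K$, its maximal ideal by $\mm_K$, and
its residue field by $\kappa$. Analytic spaces are taken in the sense of
Berkovich \cite{Ber}.

We fix the constants
\[
n=p^2,\qquad N=7n^2,\qquad q=p^h,\qquad g_0(p)=\tfrac32(q-2)(q-3),
\]
where $h$ is the least integer with $2^{h-2}\ge N$, and an element $\varpi\in k$
with $\varpi^{q-1}=p$. Let $G$ be the Lubin--Tate formal group of height $h$
with logarithm $\ell(x)=\sum_{i\ge0}x^{q^i}/p^i$. The zeros of $\ell$ in the open
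unit disc are the torsion points of $G$. The nonzero ones satisfy
$|x|\ge|\varpi|$, with equality exactly for the points of order $p$. The series
$\varpi^{-1}\ell(\varpi z)$ has coefficients in $\Z_p$ tending to $0$, and
\begin{equation}\label{eq:log}
\varpi^{-1}\ell(\varpi z)\equiv z+z^q\pmod p.
\end{equation}

For a topologically nilpotent matrix $Y$, let $\Nm(Y)$ be the sum in $G$ of its
eigenvalues. This is an integral power series in the entries of $Y$, with linear
term $\tr Y$, and $\ell(\Nm Y)=\tr\ell(Y)$. We use the same notation for
elements of central simple algebras.

\begin{proposition}\label{prop:fermat}
For every $g\ge g_0(p)$ there is a smooth projective curve $\CC_0$ of genus $g$
over $\OO_k$ such that
\begin{enumerate}[(i)]
\item the Jacobian of the special fiber has a point of order $p$;
\item the formal group $\widehat J_0$ of the Jacobian of $\CC_0$ admits
homomorphisms $\iota\colon G^N\to\widehat J_0$ and
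$\pr\colon\widehat J_0\to G^N$ with $\pr\circ\iota=\mathrm{id}$.
\end{enumerate}
\end{proposition}

The curve $\CC_0$ is a cover of a Fermat curve; see \S\ref{app:fermat}. We fix
it, and write $\iota_j$ and $\pr_j$ for the components of $\iota$ and $\pr$.

\begin{definition}
A curve $C$ over $k$ is \emph{near $\CC_0$} if it has a smooth projective model
$\CC$ over $\OO_k$ that is isomorphic to $\CC_0$ modulo $p^4$.
\end{definition}

\subsection{The main results}
We call a complex curve of genus $g$ \emph{generic} if its moduli point
generates a field of transcendence degree $3g-3$ over $\Qb$. A very general
curve is generic.

\begin{theorem}\label{thm:main}
Assume that $\gcd(r,d)=p$ is prime, and let $C$ be a generic complex curve of
genus $g\ge g_0(p)$.
\begin{enumerate}[(i)]
\item Up to isomorphism, there are only countably many curves $C'$ of genus $g$
such that $\SU_{C'}(r,d)$ is stably birational to $\SU_C(r,d)$.
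\item The variety $\SU_C(r,d)$ is not stably birational to any variety defined
over a subfield of $\C$ of transcendence degree less than $3g-3$.
\end{enumerate}
\end{theorem}

By (ii), the variety $\SU_C(r,d)$ is not stably birational to a point, to a
moduli space of quiver representations, or to any $\SU_{C'}(r',d')$ with $C'$ of
smaller genus.

The theorem follows from a $p$-adic statement. Consider a family of curves over
a smooth connected $k$-variety $B$, with relative moduli space $M_B$. We say
that the family has \emph{constant type} if there are a connected finite \'etale
cover $B'\to B$, a variety $X$, an integer $\nu$, and an isomorphism over $B'$
between open subsets of $X\times B'$ and of $M_{B'}\times\PP^\nu$ that meet
every fiber.

\begin{theorem}\label{thm:monodromy}
Suppose that a family of constant type over $B$ has a fiber $C$ near $\CC_0$.
Then $\pi_1(B)$ does not act transitively on $J[p]\setminus\{0\}$.
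\end{theorem}

\begin{remark}
We have not tried to optimize the genus bound, which is very large:
$g_0(2)=389385$. We do not treat composite values of $\gcd(r,d)$, and we do not
prove that the countable set in Theorem~\ref{thm:main}(i) consists of $C$ alone.
\end{remark}

\subsection{Outline of the proofs}
A stable point over a valued field either splits over an unramified extension,
or is \emph{wild}. In \S\ref{sec:wild} we show that a wild point reduces to
$L^{\oplus p}$ for a $p$-torsion line bundle $L$, which we call its
\emph{color}.

In \S\ref{sec:nocurve} we single out the \emph{good} points, and prove that no
rational curve joins a good point to a split one. By Lemma~\ref{lem:split}, a
stable birational equivalence must then send good points to wild points. The
color of the image is constant along any path of good points.

In \S\ref{sec:construct} we find a nonzero $\eta\in J[p]$ and a path of good
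points from a point $y$ to its translate $\eta y$. Transporting this path along
a family of constant type shows that every monodromy translate of $\eta$
preserves a color, and so reduces to zero. This proves
Theorem~\ref{thm:monodromy}.

If Theorem~\ref{thm:main} failed, the moduli space of curves would be fibered by
families of constant type. By \cite{FKW} their monodromy would be the whole
symplectic group, which gives a contradiction.

\section{The example of rank 2}\label{sec:rank2}

This section is only an illustration, and is not used in the proofs.

Let $p=2$, and let $a,b$ be units of a valued field whose reductions are
$2$-independent. Since $-1\equiv1$, the quaternion algebra $D=(a,b)$ has the
commutative residue algebra $\kappa(\sqrt a,\sqrt b)$. A point with algebra $D$
close to the trivial bundle is described by $g$ elements of $D$. At the scale
$|\varpi|$, the triviality of the determinant yields $N$ residues
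$\xi=c_0+c_1\sqrt a+c_2\sqrt b+c_3\sqrt{ab}$, each of which satisfies
\begin{equation}\label{eq:rank2}
c_0=\xi^q=\bigl(c_0^2+ac_1^2+bc_2^2+ab\,c_3^2\bigr)^{q/2}.
\end{equation}
This equation defines a form of $\mathbb G_a^3$ that contains no rational curve
over $\kappa$: a pole of $\xi$ gives the right-hand side a pole that the
left-hand side cannot match. A rational curve in $M$ may also vary $a$ and $b$.
However, the freedom gained in this way does not grow with $N$, while the number
of constraints does.

The $2$-torsion points that come from $G$ act on \eqref{eq:rank2} by translating
$c_0$ by elements of $\F_q$. They merely permute the solutions lying over given
$a,b,c_1,c_2,c_3$. A $2$-torsion point with nonzero reduction, on the other
hand, moves the whole neighborhood of the trivial bundle off itself. The stable
birational type detects this difference.

\section{Wild points and the local structure of the moduli space}
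\label{sec:wild}

In \S\S\ref{sec:wild}--\ref{sec:monodromy}, the curve $C$ is near $\CC_0$. We fix
its model $\CC$ and the isomorphism modulo $p^4$, and denote by $\overline J$
the Jacobian of the special fiber.

\subsection{The color of a wild point}
A division algebra $D$ of degree $p$ over a valued field $K$ carries the
multiplicative norm $|x|=|\Nrd x|^{1/p}$. We write $\Lambda$ for its unit ball,
and $\DD=\Lambda/\mm_K\Lambda$ for its residue division algebra.

\begin{definition}
A point $y\in M^\st(K)$ is \emph{wild} if $D_y$ is a division algebra and $\DD$
is a purely inseparable field extension of $\kappa$.
\end{definition}

A stable point that is not wild splits over a finite unramified extension.
Indeed, as $p$ is prime, we may assume that $D_y$ is a division algebra. By the
Jacobson--Noether theorem, $\DD\setminus\kappa$ contains an element separable
over $\kappa$, and a lift of it generates an unramified maximal subfield.

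\begin{proposition}\label{prop:color}
Let $y\in M^\st(K)$ be wild. Over some valued extension of $K$, the
corresponding bundle extends to $\CC$ with special fiber $L^{\oplus p}$, where
$L\in\overline J[p](\overline\F_p)$.
\end{proposition}

\begin{proof}
Write $D=D_y$, and choose a rational generator $e$ of $\mathcal E_y$. Let $z$ be
a closed point of $\CC_\kappa$. Since $\kappa$ is infinite, there is a function
$t$ on a neighborhood of $z$ in $\CC_{\OO_K}$ that is \'etale at $z$ and
satisfies $\kappa(t(z))=\kappa(z)$. It identifies the closed points of $C_K$
specializing to $z$ with those of $\mathbb A^1_K$ specializing to $t(z)$, and it
identifies their completed local rings.

The lattice $e^{-1}\mathcal E_y$ is nonstandard at finitely many of these
points. Consider the right $D[t]$-lattice in $D\otimes K(t)$ that has the same
completions there and is standard elsewhere. It has a generator $f(t)$, because
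$D[t]$ is a principal right ideal domain. Then $e_z=ef(t)$ generates
$\mathcal E_y$ at all points specializing to $z$, hence on the generic fiber of
an affine neighborhood $\mathcal U_z$ of $z$. Finitely many of the
$\mathcal U_z$ cover $\CC_{\OO_K}$.

The ring $R$ of an affine open subset meeting the special fiber is a free
$\OO_K$-module \cite[I.3.3.1]{RG}. So $\Lambda\otimes R$ is the unit ball of a
norm on $D\otimes R$. This norm is multiplicative, because
$\DD\otimes_\kappa R/\mm_KR$ is a domain, and it extends to $D\otimes K(C)$.
Rescale the $e_z$ by constants so that $e^{-1}e_z$ has norm $1$. The transition
functions and their inverses then lie in
$\Lambda\otimes\OO(\mathcal U_z\cap\mathcal U_{z'})$. Their reductions define a
line bundle $L$ on $\CC_\DD$.

Let $\Omega\supset K$ be spherically complete and algebraically closed, and
write $D\otimes\Omega=\operatorname{End}(V)$. The bounded ring $\Lambda$
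preserves a free $\OO_\Omega$-lattice in $V$; let $\overline V$ be its
reduction. Our transition functions define a model of the bundle with special
fiber $L\otimes_\DD\overline V$. As $\DD/\kappa$ is purely inseparable, this is
an iterated extension of $p$ copies of $L$. Its determinant is trivial, so $L$
is a $p$-torsion point of $\overline J$. Hence $L$ is defined over
$\overline\F_p$, and $L\otimes_\DD\overline V\cong L^{\oplus p}$.
\end{proof}

We call $\col(y)=L$ the \emph{color} of $y$. If $\eta\in J[p]$ has reduction
$\overline\eta$, then
\begin{equation}\label{eq:color}
\col(\eta y)=\col(y)+\overline\eta.
\end{equation}
The relative moduli space of $\CC$ is projective over $\OO_k$ \cite{La}, and the
preimage in $M^\an$ of a closed point of its special fiber is open. It follows
that \emph{the color is constant on every connected subset of $M^\an$ that
consists of images of wild points}.

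\subsection{Matrix coordinates}
Choose disjoint sections $x_0,x_1$ of $\CC_0$. Let $A$ be a line bundle of
degree $g$ such that $A(-x_0)$ and $A(-x_1)$ have no sections on the special
fiber. Suppose that $E$ has degree $0$, and that $H^0(E\otimes A(-x_i))=0$ for
$i=0,1$. Then the evaluations of $H^0(E\otimes A)$ at $x_0$ and at $x_1$ are
isomorphisms. They give an isomorphism $S_A(E)\colon E_{x_0}\to E_{x_1}$,
normalized by $S_A(\OO)=1$. Given such line bundles $A_0,\dots,A_g$, put
\[
X_i(E)=S_{A_0}(E)^{-1}S_{A_i}(E)-1\in\operatorname{End}(E_{x_0}),
\qquad i=1,\dots,g.
\]
These endomorphisms are functorial in $E$ and commute with base change.

\begin{lemma}\label{lem:coord}
One can choose the $A_i$ so that, for every $m$, the map $X=(X_1,\dots,X_g)$
identifies the formal deformation space of $\OO^{\oplus m}$, framed at $x_0$,
with the formal neighborhood of $0$ in the space $\mathrm{Mat}_m^g$ of
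$g$-tuples of matrices.
\end{lemma}

\begin{proof}
The deformation space is formally smooth with tangent space
$\mathrm{Mat}_m\otimes H^1(\OO)$, and the differential of $X$ is obtained from
that for $m=1$ by tensoring with $\mathrm{Mat}_m$. So we may take $m=1$, and
work on the special fiber.

For $v\in H^1(\OO)$, with first-order deformation $L_v$, write
$S_A(L_v)=1+\epsilon\,\phi_v(A)$. The function $\phi_v$ on $\mathrm{Pic}^g$ is
the logarithmic derivative along $v$ of a rational section with divisor
$\Theta_{x_1}-\Theta_{x_0}$, where $\Theta_x=\{A: h^0(A(-x))>0\}$. The Gauss map
of the theta divisor is dominant. Hence, for $v\ne0$, the function $\phi_v$ has
a pole along $\Theta_{x_0}$, and is not constant. Therefore the linear forms
$v\mapsto\phi_v(A)-\phi_v(A_0)$ span the dual of $H^1(\OO)$, and we choose a
basis among them.
\end{proof}

\begin{lemma}\label{lem:nc}
For $m\ge1$, let $f_m$ be a conjugation-invariant power series on
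$\mathrm{Mat}_m^g$, with coefficients in $\OO_k$ and no constant term. Assume
that $f_{m+m'}(X\oplus X')=f_m(X)+_Gf_{m'}(X')$. Then there is a noncommutative
power series $\lambda\in\OO_k\langle\!\langle X_1,\dots,X_g\rangle\!\rangle$
without constant term such that $f_m(X)=\Nm\lambda(X)$ for all $m$.
\end{lemma}

The proof is in \S\ref{app:nc}. The two lemmas give series
$\lambda_1,\dots,\lambda_N$ such that
\begin{equation}\label{eq:det}
\pr_j(\det E)=\Nm\lambda_j(X(E))
\end{equation}
for every infinitesimal deformation $E$ of a trivial bundle on $\CC_0$.

Now reduce $x_0$, $x_1$ and the $A_i$ modulo $p^4$, and lift them to $\CC$. We
obtain endomorphisms $X_i$ for bundles on $\CC$, and \eqref{eq:det} holds for
them modulo $p^4$. On an open subset of $M^\st$, the $X_i$ are algebraic
sections of $\mathcal End(E_{x_0})$.

\subsection{The trace equation}
Let $y$ be wild of color $0$. By Proposition~\ref{prop:color} and
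semicontinuity, the elements $X_i\in D_y$ are defined, and $|X_i|<1$. Put
\[
Z_j=\varpi^{-1}\lambda_j(X)\in D_y,\qquad j=1,\dots,N.
\]

\begin{lemma}\label{lem:trace}
Assume that $\Trd\Lambda\subset p\OO_K$ and $|Z_j|\le1$. Let
$\tau\colon\DD\to\kappa$ be the reduction of $p^{-1}\Trd$, and let
$\xi_j\in\DD$ be the reduction of $Z_j$. Then $\DD^p\subset\kappa$, $\tau(1)=1$
and $\tau(\xi_j)=-\xi_j^q$.
\end{lemma}

\begin{proof}
Every element of $\DD$ has degree at most $p$, so $\DD^p\subset\kappa$. Clearly
$\tau(1)=1$. Applying \eqref{eq:det} to the model of
Proposition~\ref{prop:color} gives $|\Nm(\varpi Z_j)|\le|p|^4$, hence
$|\Trd\ell(\varpi Z_j)|\le|p|^4$. Dividing by $p\varpi$ and using
\eqref{eq:log}, we get $\tau(\xi_j+\xi_j^q)=0$. Finally,
$\xi_j^q\in\kappa$.
\end{proof}

\section{The no-curve theorem}\label{sec:nocurve}

\subsection{Configurations in characteristic $p$}
Let $F$ be a field of characteristic $p$ with $[F:F^p]<\infty$. Below, $\alpha$
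runs over $\{0,\dots,p-1\}^2$, and $\xi^\alpha=\xi_1^{\alpha_1}\xi_2^{\alpha_2}$.

\begin{definition}
A \emph{configuration} over $F$ consists of a field extension $\DD/F$ of degree
$p^2$ with $\DD^p\subset F$, an $F$-linear form $\tau\colon\DD\to F$, and
elements $\xi_1,\dots,\xi_N\in\DD$, such that
\[
\DD=F(\xi_1,\xi_2),\qquad\tau(1)=1,\qquad\tau(\xi_j)=-\xi_j^q\quad(1\le j\le N).
\]
Its \emph{coordinates} are $\xi_1^p$, $\xi_2^p$, the values $\tau(\xi^\alpha)$,
and the elements $c_{j\alpha}\in F$ defined by
$\xi_j=\sum_\alpha c_{j\alpha}\xi^\alpha$. It is \emph{nondegenerate} if the
absolute differentials $dc_{j\alpha}\in\Omega_F$, for $j\ge3$ and $\alpha\ne0$,
are linearly independent.
\end{definition}

\begin{proposition}\label{prop:rigid}
Assume that $[\kappa:\kappa^p]<\infty$. The coordinates of a nondegenerate
configuration over $F=\kappa(t)$ lie in $\kappa$.
\end{proposition}

\begin{proof}
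We work with sheaves on $\PP^1_\kappa$. We use repeatedly that a subsheaf of
$\bigoplus\OO(e_i)$ has degree at most $\sum\max(e_i,0)$.

Let $\RR$ be the integral closure of $\OO$ in $\DD$, a vector bundle of rank
$n=p^2$. A regular function on an integral proper curve that vanishes somewhere
is zero. So $H^0(\RR(-1))=0$, and $\RR=\bigoplus\OO(-s_i)$ with $s_i\ge0$. Since
$\tau(1)=1$, we have $\tau(\RR)=\OO(\Delta)$ with $\Delta$ effective. Put
\[
s=\sum s_i,\qquad m=\deg\Delta.
\]
We will show that $s=m=0$ by estimating the degree of one sheaf from both sides.

\smallskip\noindent\emph{Step 1: derivations.}
The sheaf $\mathcal T$ of absolute derivations of $\OO$ is the direct sum of
$\OO(2)$ and a trivial bundle. Let $\mathcal B$ be the sheaf of additive
operators $\delta$ on $\RR$ for which there is $\overline\delta\in\mathcal T$
with $\delta(fx)=\overline\delta(f)x+f\delta(x)$ for $f\in\OO$ and $x\in\RR$. It
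is an extension of $\mathcal T$ by $\mathcal End(\RR)$. So $\deg\mathcal B=2$,
and its subsheaves have degree at most $2+ns$.

Let $\mathcal A$ be the kernel of the $\OO$-linear map
\[
\mathcal B\longrightarrow
\mathcal Hom(\RR\otimes\RR,\RR)\oplus\mathcal Hom(\RR,\OO(2\Delta))
\]
whose components are $\delta(xx')-\delta(x)x'-x\delta(x')$ and
$\overline\delta\tau(x)-\tau(\delta x)$. Thus $\mathcal A$ consists of the
derivations of $\RR$ that preserve $\OO$ and commute with $\tau$. The image of
this map has degree at most $2n^2s+s+2nm$. It follows that every quotient
$\mathcal I$ of $\mathcal A$ satisfies
\begin{equation}\label{eq:lower}
\deg\mathcal I\ge-(2n^2+n+1)s-2nm\ge-3n^2(s+m).
\end{equation}

\smallskip\noindent\emph{Step 2: poles.}
Let $v$ be the normalized valuation of $F$ at a closed point, and let $\Delta_v$
be the multiplicity of $\Delta$ there. The valuation extends uniquely to $\DD$,
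with values in $\frac1p\Z$. If $v(\xi_j)=-\epsilon<0$, then the equation
$\tau(\xi_j)=-\xi_j^q$ gives
\[
q\epsilon\le\Delta_v+\lceil\epsilon\rceil\le\Delta_v+p\epsilon.
\]
As $q-p\ge4n$, we obtain
\begin{equation}\label{eq:pole}
v(\xi_j)\ge-\Delta_v/4n.
\end{equation}

A derivation of $\RR$ at most doubles the order of a pole. So for
$\delta\in\mathcal A$, the element $\delta\xi_j$ lies in the sheaf
$\RR'\supset\RR$ defined by the conditions $v(x)\ge-\Delta_v/2n$. The torsion
sheaf $\RR'/\RR$ has degree at most $m/2$. Moreover,
$\tau(\delta\xi_j)=-\delta(\xi_j^q)=0$. Hence $\delta\xi_j$ lies in
$\mathcal L=\RR'\cap\ker\tau$. Since $\tau(\RR')\supset\OO(\Delta)$, we have
\[
\deg\mathcal L\le-s+m/2-m\le-(s+m)/2.
\]
Every subsheaf of $\RR'$, and so of $\mathcal L$, has degree at most $m/2$.

\smallskip\noindent\emph{Step 3: comparison.}
Let $\mathcal I$ be the image of the map $\mathcal A\to\mathcal L^{\oplus(N-2)}$
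that sends $\delta$ to $(\delta\xi_3,\dots,\delta\xi_N)$. Consider the
derivations of $F$ that kill the $n+1$ elements $\xi_1^p$, $\xi_2^p$ and
$\tau(\xi^\alpha)$, $\alpha\ne0$. Each extends to $\DD$ with
$\delta\xi_1=\delta\xi_2=0$. The extension commutes with $\tau$, and
$\delta\xi_j=\sum_\alpha\delta(c_{j\alpha})\xi^\alpha$. Since
$\ker\tau\cong\DD/F$, nondegeneracy shows that $\mathcal I$ has corank at most
$n+1$.

Filter $\mathcal I$ by the coordinates of $\mathcal L^{\oplus(N-2)}$. The $N-2$
graded pieces are subsheaves of $\mathcal L$, and all but at most $n+1$ of them
have full rank. By Step 2,
\begin{equation}\label{eq:upper}
\deg\mathcal I\le-(N-n-3)\frac{s+m}2+(n+1)\frac m2\le-(N-2n-4)\frac{s+m}2.
\end{equation}
As $N-2n-4>6n^2$, the inequalities \eqref{eq:lower} and \eqref{eq:upper} force
$s=m=0$.

Now $\RR$ is trivial, and by \eqref{eq:pole} the $\xi_j$ are global sections of
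it. The $\xi^\alpha$ therefore form a $\kappa$-basis of $H^0(\RR)$. Both $\tau$
and the $p$-th power map send $H^0(\RR)$ to $H^0(\OO)=\kappa$, and the result
follows.
\end{proof}

\subsection{Good points in characteristic $0$}
We write $Z^\alpha=Z_1^{\alpha_1}Z_2^{\alpha_2}$.

\begin{definition}
Let $K$ be a valued field with $[\kappa:\kappa^p]<\infty$. A wild point
$y\in M^\st(K)$ of color $0$ is \emph{good} if
\begin{itemize}
\item $\Trd\Lambda\subset p\OO_K$, and $|Z_j|\le1$ for all $j$;
\item the $Z^\alpha$ form an $\OO_K$-basis of $\Lambda$;
\item the configuration $(\DD,\tau,\xi_1,\dots,\xi_N)$ given by
Lemma~\ref{lem:trace} is nondegenerate.
\end{itemize}
\end{definition}

\begin{remark}\label{rem:extend}
If a free $\OO_K$-order in a central simple algebra reduces to a field, then its
norm is multiplicative, so the algebra is a division algebra with this order as
unit ball. Consequently, a good point remains good over any valued extension
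whose residue field is separable and finitely generated over $\kappa$.
\end{remark}

\begin{theorem}\label{thm:nocurve}
No morphism $\varphi\colon\PP^1_K\to M$ joins a good point to a split stable
point.
\end{theorem}

\begin{proof}
Assume that $y=\varphi(0)$ is good, and let $D(t)$ be the algebra at the generic
point of $\PP^1_K$. For $\rho>0$, let $K_\rho$ be the completion of $K(t)$ for
the Gauss norm with $|t|_\rho=\rho$. Let $y_\rho\in M^\st(K_\rho)$ be the induced
point, and $D_\rho$ its algebra. Put $y_0=y$. These points form a path in
$M^\an$.

We begin with a remark on continuity. Suppose that $y_{\rho_1}$ is wild of color
$0$. Choose a basis of $D(t)$, specializing to a basis of $D_y$ if $\rho_1=0$,
whose supremum norm at $\rho_1$ is sufficiently close to the norm of
$D_{\rho_1}$. The words of length $l$ in the $X_i$ then have coordinates of size
$O(\vartheta^l)$ for some $\vartheta<1$, uniformly for $\rho$ near $\rho_1$. So
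the $Z_j$ are defined near $\rho_1$, and their coordinates are uniform limits of
rational functions. The same holds for any rational expression $f$ in these
coordinates whose denominator is nonzero at $\rho_1$. In particular, $|f|_\rho$
is continuous. If $\rho_1=1$, we also have:
\begin{itemize}
\item[$(*)$] if $|f|_\rho<1$ for all $\rho<1$ close to $1$, then $|f|_1\le1$,
and the reduction of $f$ in $\kappa(t)$ vanishes at $t=0$.
\end{itemize}

Let $\mathbf z$ be the list formed by the structure constants of the basis
$Z^\alpha$, the coordinates of the $Z_j$ in this basis, and the elements
$p^{-1}\Trd Z^\alpha$. Let $I\subset[0,\infty)$ be the set of $\rho$ for which
$y_\rho$ is wild of color $0$, the $Z^\alpha$ form a basis of $D_\rho$, and
\begin{equation}\label{eq:close}
|\mathbf z-\mathbf z(y)|_\rho<1.
\end{equation}
Then $0\in I$. By Remark~\ref{rem:extend}, condition \eqref{eq:close} implies
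that $y_\rho$ is wild. Together with the continuity above and the constancy of
the color, this shows that $I$ is open.

We claim that $[0,\rho_1)\subset I$ implies $\rho_1\in I$. Rescaling $t$, we may
assume that $\rho_1=1$. For $x\in D(t)$, the inequality
\[
|\Trd x|_\rho^p\le|p|^p\,|\Nrd x|_\rho
\]
holds for $0<\rho<1$. It therefore holds for $\rho=1$, and by density it holds
on all of $D_1$. So $D_1$ has no idempotent of rank one, and is a division
algebra. If $|x|\le1$, Newton's identities show that the reduced characteristic
polynomial of $x$ reduces to $T^p-\Nrd x$. By the Jacobson--Noether theorem,
$y_1$ is wild. Its color is $0$, and $|Z_j|_1\le1$ by the continuity of
$|\Nrd Z_j|_\rho$.

Apply $(*)$ to $\Nrd Z_i-\Nrd Z_i(y)$ for $i=1,2$. We see that the elements
$\xi_1^p,\xi_2^p\in\kappa(t)$ attached to $y_1$ specialize at $t=0$ to those
attached to $y$. Functions whose values at $t=0$ have independent differentials
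in $\Omega_\kappa$ have independent differentials in $\Omega_{\kappa(t)}$. So
$\xi_1$ and $\xi_2$ generate an extension of degree $p^2$, and the $Z^\alpha$
form a basis of the unit ball of $D_1$.

By Lemma~\ref{lem:trace}, we obtain a configuration over $\kappa(t)$. By $(*)$,
its coordinates specialize to those of $y$, and so it is nondegenerate.
Proposition~\ref{prop:rigid} now shows that its coordinates are equal to those
of $y$. They determine the reduction of $\mathbf z$, so \eqref{eq:close} holds
at $\rho=1$. This proves the claim.

We conclude that $I=[0,\infty)$, so every $D_\rho$ is a division algebra. If
$\varphi(\infty)$ were stable and split, the algebra would split on a disc
around $\infty$, and $D_\rho$ would be split for large $\rho$.
\end{proof}

\section{Good points and their translates}\label{sec:construct}

\begin{proposition}\label{prop:path}
There is a nonzero $\eta\in J[p]$ with the following property. For every dense
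open $W\subset M$, there are a valued field $K$, a good point $y\in W(K)$, and a
path in $W^\an$ from the image of $y$ to the image of $\eta y$ that consists of
images of good points.
\end{proposition}

The proof occupies this section.

\subsection{The algebra}
Let $K^0$ be the completion of $k(a,b,w_{j\alpha})$ for the Gauss norm, where
$1\le j\le N$ and $\alpha\ne0$, and let $\kappa^0$ be its residue field. Let
$\zeta$ be a primitive $p$-th root of unity. Define $D$ by generators $u,v$ and
relations
\[
u^p=a,\qquad v^p=b,\qquad vu=\zeta uv.
\]
The monomials $u^{\alpha_1}v^{\alpha_2}$ span an order $\Lambda$ whose reduction
is the field $\kappa^0(a^{1/p},b^{1/p})$. We have
$\Trd\Lambda\subset p\OO_{K^0}$, and $\Lambda/(\zeta-1)$ is commutative. Note
that $|\zeta-1|<|\varpi|$.

The elements $T_j=\sum_{\alpha\ne0}w_{j\alpha}u^{\alpha_1}v^{\alpha_2}$ have
trace zero. By \eqref{eq:log}, the equation $\ell(\varpi z)=\varpi T_j$ reduces
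to the separable equation $z+z^q=\overline T_j$. Its solutions are
\[
\xi_j=\overline T_j+c_j,\qquad\text{where}\quad
c_j+c_j^q=-\overline T_j^{\,q}\in\kappa^0.
\]
No such $c_j$ lies in $\kappa^0$, because the degree $(p-1)q/p$ of
$\overline T_j^{\,q}$ in $a$ is not divisible by $q$.

Let $K/K^0$ be the unramified Galois extension with residue field
$\kappa=\kappa^0(c_1,\dots,c_N)$, and extend $D$ and $\Lambda$ to $K$. Hensel's
lemma in the field $K(T_j)$ gives $Y_j$ such that $\ell(Y_j)=\varpi T_j$ and
$Y_j/\varpi$ reduces to $\xi_j$. We have $\ell(\Nm Y_j)=0$ and
$|\Nm Y_j|\le\max(|p\varpi|,|\varpi|^2)<|\varpi|$. Therefore
\begin{equation}\label{eq:normzero}
\Nm Y_j=0.
\end{equation}
Choose $\sigma\ne1$ in $\Gal(K/K^0)$. It fixes the $T_j$ and moves some $c_j$.
Hence
\[
\sigma Y_j=Y_j+_G\eta_j,\qquad\text{with }\eta_j\in G[p]\text{ not all zero.}
\]

The $\xi_j$ form a nondegenerate configuration. Indeed, $\xi_1$ and $\xi_2$
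generate $\DD$, because the coefficients of $\overline T_1$ and $\overline T_2$
are independent variables. For $j\ge3$, extend $\partial/\partial w_{j\alpha}$
to $\DD$ so that it kills $\overline u$ and $\overline v$. It sends $\xi_j$ to
$\overline u^{\alpha_1}\overline v^{\alpha_2}$, and kills the other $\xi_i$.
These monomials, for $\alpha\ne0$, form a basis of $\DD/\kappa$, and so do the
$\xi^\alpha$. So the matrix $(\partial c_{i\beta}/\partial w_{j\alpha})$, with
$i,j\ge3$ and $\alpha,\beta\ne0$, is invertible.

\subsection{The bundles}
Cover $\CC$ by two affine open sets $\mathcal U$ and $\mathcal V$. Let $R$ be
the $p$-adic completion of $\OO(\mathcal U\cap\mathcal V)\otimes\OO_K$. An
element $\gamma\in1+\mm_K(\Lambda\otimes R)$ glues a locally free right
$\Lambda\otimes\OO$-module of rank one on the formal curve. By GAGA, it defines
a $K$-point of the moduli space of semistable bundles of rank $p$ and degree
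$0$. The determinant is glued by $\Nrd\gamma$.

Call $\gamma$ \emph{admissible} if
\begin{enumerate}[(a)]
\item the line bundle glued by $\Nrd\gamma$ is trivial modulo $p^4$;
\item the line bundle over $\Lambda/(\zeta-1)$ glued by $\gamma$ is
$\iota(Y_1,\dots,Y_N)$ or its conjugate under $\sigma$.
\end{enumerate}
By (a), the determinant has a unique $p$-th root that is trivial modulo $p^3$.
Twisting by its inverse, we obtain a point $y(\gamma)\in M(K)$.

\begin{lemma}\label{lem:admissible}
If $\gamma$ is admissible, then $y(\gamma)$ is good. The same holds over any
valued extension of $K$ as in Remark~\ref{rem:extend}.
\end{lemma}

\begin{proof}
The construction of the $X_i$ applies to our $\Lambda\otimes\OO$-module, and
commutes with reduction modulo $\zeta-1$. By (b) and the rank-one case of
\eqref{eq:det}, the tuple $(\lambda_j(X))$ is congruent modulo $\zeta-1$ to
$(Y_j)$ or to $(\sigma Y_j)$. So the $Z_j$ reduce to the $\xi_j$, or to the
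$\sigma\xi_j$. In particular, the $X_i$ generate $D$. They preserve the fiber at
$x_0$ of any subbundle of degree $0$, so the bundle is stable. Its algebra is
$D$ and its color is $0$, and the remaining conditions were checked above.
\end{proof}

\subsection{The path}
Choose power series $\theta_j(z)$, with constant term $1$ and coefficients in
$\OO(\mathcal U\cap\mathcal V)$, that glue the line bundle $\iota_j(z)$ modulo
$p^4$. Since $\iota_j$ is a homomorphism, we have
\[
\theta_j(z+_G\eta_j)\equiv\theta_j(\eta_j)\,U_j(z)\,\theta_j(z)\,V_j(z)
\pmod{p^4},
\]
where $U_j$ and $V_j$ are power series with constant term $1$ and coefficients
in $\OO(\mathcal U)$ and $\OO(\mathcal V)$ respectively. For $|t|\le1$, consider
the ordered products
\[
\gamma=\prod_{j=1}^N\theta_j(Y_j),\qquad
\gamma_t=\prod_{j=1}^N\theta_j(\eta_j)\,U_j(tY_j)\,\theta_j(Y_j)\,V_j(tY_j).
\]

These elements are admissible. Indeed, modulo $p^4$ the cocycle
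$\Nrd\theta_j(Y_j)$ glues $\iota_j(\Nm Y_j)$, which is trivial by
\eqref{eq:normzero}, and $\Nrd\theta_j(\eta_j)$ glues $p\,\iota_j(\eta_j)=0$.
The factors $U_j$ and $V_j$ contribute only coboundaries, both to the reduced
norm and modulo $\zeta-1$.

Put $\theta=\prod_j\theta_j(\eta_j)$. Then $\gamma_0=\theta\gamma$, and
$\gamma_1\equiv\sigma\gamma$ modulo $p^4$. The $p$-th power of the line bundle
glued by $\theta$ is trivial modulo $p^4$. So this line bundle is congruent
modulo $p^3$ to a unique $\eta\in J[p]$. We have $\eta\ne0$, since the $\eta_j$
are not all zero modulo $p^3$.

For $\epsilon\in p^4\Lambda\otimes R$, the element $\gamma+\epsilon$ is
admissible. The points $y(\gamma+\epsilon)$ are Zariski dense in $M$: as
\v Cech cochains surject onto $H^1(\mathcal End\,E)$, the map
$\epsilon\mapsto y(\gamma+\epsilon)$ is a submersion at $0$. Choose $\epsilon$
so that $y=y(\gamma+\epsilon)$ and $\eta y$ lie in $W$. The admissible elements
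\[
\gamma_t+(1-t)\,\theta\epsilon+t\,\bigl(\sigma(\gamma+\epsilon)-\gamma_1\bigr)
\]
define a morphism from the closed unit disc over $K$ to $M^\an$. It sends $0$ to
$\eta y$ and $1$ to $\sigma y$, and $\sigma y$ has the same image in $M^\an$ as
$y$.

The preimage of $M\setminus W$ is a finite set of classical points of the disc.
The interior points of the path from $0$ to $1$ are not classical, and their
residue fields are rational function fields over $\kappa$. By
Lemma~\ref{lem:admissible}, the image of this path has the required properties.
This proves Proposition~\ref{prop:path}.\qed

\section{Monodromy along families of constant type}\label{sec:monodromy}

A point of $M\times\PP^\nu$ will be called good, wild or split if its first
component is, and its color is that of its first component.

\begin{lemma}\label{lem:image}
Let $y$ be a good $K$-point of $M\times\PP^\nu$. Let $k\subset k'\subset K$ be a
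subfield with $\trdeg(k'/k)\le1$, and let $\psi$ be a birational self-map of
$(M\times\PP^\nu)_{k'}$. If $\psi$ is a local isomorphism at $y$, and
$\psi(y)\in M^\circ\times\PP^\nu$, then $\psi(y)$ is wild.
\end{lemma}

\begin{proof}
Otherwise $\psi(y)$ splits over a finite unramified extension $K'$, over which
$y$ is still good. Choose a $k$-point $z$ of $M^\circ\times\PP^\nu$ such that
$\psi^{-1}$ is defined at $z$ and $\psi^{-1}(z)$ is stable. By
Lemma~\ref{lem:split}, a rational curve over $K'$ joins $\psi(y)$ to $z$. Its
image under $\psi^{-1}$ joins $y$ to the $k'$-point $\psi^{-1}(z)$, which is
split by Tsen's theorem. This contradicts Theorem~\ref{thm:nocurve}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monodromy}]
Let $\eta$ be as in Proposition~\ref{prop:path}, and let $\eta'$ lie in its
monodromy orbit. We show that $\overline{\eta'}=0$. This suffices, because
$J[p]$ surjects onto $\overline J[p](\overline\F_p)$, which is nonzero by
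Proposition~\ref{prop:fermat}(i).

We may assume that the connected cover $B'$ trivializes the $p$-torsion of the
relative Jacobian. There are then points $b_0,b_1\in B'(k)$ with fiber $C$, and
a torsion section $b\mapsto\eta_b$ with $\eta_{b_0}=\eta$ and
$\eta_{b_1}=\eta'$. Replace $B'$ by the normalization of an irreducible curve
through $b_0$ and $b_1$. The hypothesis gives an algebraic family of birational
maps
\[
f_b\colon M\times\PP^\nu\dashrightarrow M_b\times\PP^\nu,\qquad b\in B',\qquad
f_{b_0}=\mathrm{id}.
\]
Put $f=f_{b_1}$ and $\psi_b=f\circ f_b^{-1}\circ\eta_b\circ f_b$. These are
birational self-maps of $M\times\PP^\nu$, and
\[
\psi_{b_0}=f\circ\eta,\qquad\psi_{b_1}=\eta'\circ f.
\]

Fix a general $o\in\PP^\nu(k)$, and identify $M$ with $M\times\{o\}$. There is a
dense open $W\subset M$ with the following property. The map $f$ is a local
isomorphism along $W$, the family $\psi$ is a local isomorphism along
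$\{b_0,b_1\}\times W$, and the images lie over $M^\circ$. Let $y\in W(K)$ be
given by Proposition~\ref{prop:path}. By Lemma~\ref{lem:image}, the map $f$
sends the path from $y$ to $\eta y$ to a path of wild points. Hence
\begin{equation}\label{eq:first}
\col f(y)=\col f(\eta y).
\end{equation}

Next, choose a semistable model over $\OO_k$ of the compactification of $B'$,
with $b_0$ and $b_1$ marked, and extend it to $\OO_K$. Its skeleton contains a
path from $b_0$ to $b_1$ in $(B'_K)^\an$. An interior point $b$ of this path lies
over the generic point of $B'_K$, and the residue field of its valued field
$\mathcal H(b)$ is separable and finitely generated over $\kappa$. So $y$ is good
over $\mathcal H(b)$. By Lemma~\ref{lem:image} with $k'=k(B')$, the point
$\psi_b(y)$ is wild. The same holds at the two ends, with $k'=k$. The color is
constant along this path, so
\begin{equation}\label{eq:second}
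\col f(\eta y)=\col\bigl(\eta'f(y)\bigr).
\end{equation}
Equations \eqref{eq:color}, \eqref{eq:first} and \eqref{eq:second} give
$\overline{\eta'}=0$.
\end{proof}

\section{Application of the incompressibility theorem}\label{sec:final}

Let $\mathcal M_g$ be the moduli space of curves over $\Qb$. We use the
following result.

\begin{theorem}[{\cite[Corollary 4]{FKW}}]\label{thm:FKW}
The level-$p$ cover $\mathcal M_g[p]\to\mathcal M_g$ has essential dimension
$3g-3$ at $p$. That is, even after a generically finite base change of degree
prime to $p$, it is not birationally the pullback of a cover of a variety of
dimension less than $3g-3$.
\end{theorem}

By \cite{KS}, it suffices to prove Theorem~\ref{thm:main} for $(r,d)=(p,0)$. For
$x,y\in\mathcal M_g(\C)$, write $x\sim y$ if the corresponding moduli spaces are
stably birational. This equivalence relation is preserved by $\Aut(\C/\Qb)$. Let
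$e$ be the maximum of $\trdeg(\Qb(x,y)/\Qb(x))$ over all pairs of generic points
with $x\sim y$. Our goal is to prove that $e=0$. Algebraic closures are taken in
$\C$.

\begin{lemma}\label{lem:leaves}
There are a generic point $y$, with field $F=\Qb(y)$, and an algebraically
closed subfield $k_0\subset\overline F$ of transcendence degree $3g-3-e$, such
that
\begin{enumerate}[(i)]
\item any two conjugates of $y$ over $k_0$ are equivalent;
\item $k_0$ is stable under $\Gal(\overline F/F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(x,y)$ attain the maximum. Let $B$ be the locus of $y$ over
$\overline{\Qb(x)}$, and let $k_0$ be the algebraic closure of the field of
definition of $B$. Thus $\dim B=e$, and $y$ is a generic point of $B$ over
$k_0$.

We make an observation. Suppose that the very general points of an irreducible
subvariety of dimension $e$ are generic and equivalent to $y$. Then this
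subvariety is defined over $\overline F$. Indeed, the locus over $\overline F$
of such a point contains the subvariety, and has dimension at most $e$.

The very general points of $B$ are conjugate to $y$ over $\Qb(x)$, so they are
equivalent to $x$ and to $y$. By the observation, $k_0\subset\overline F$, and
hence $\trdeg k_0=3g-3-e$. We also see that any two conjugates of $y$ that are
independent over $k_0$ are equivalent. Comparing two arbitrary conjugates with a
third one, independent of both, gives (i).

Let $\beta\in\Aut(\C/F)$. Choose $\chi\in\Aut(\C/k_0)$ such that $\chi y$ is
independent of $y$ over $k_0$. The very general points of $\chi\beta B$ are
equivalent to $\chi y$, and so to $y$. By the observation,
$\chi\beta k_0\subset\overline F\cap\chi\overline F=k_0$. Therefore
$\beta k_0\subset k_0$, which proves (ii).
\end{proof}

Let $C_y$ be the curve over $F$ corresponding to $y$. Let $F'/F$ be the
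extension generated by the $p$-torsion of its Jacobian; its Galois group is
$\mathrm{Sp}_{2g}(\F_p)$. Let $B$ be the locus of $y$ over $k_0$. The geometric
monodromy group along $B$ is $H=\Gal(F'k_0/Fk_0)$.

\begin{lemma}\label{lem:big}
If $e>0$, then $H=\mathrm{Sp}_{2g}(\F_p)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:leaves}(ii), the extension $Fk_0/F$ is Galois, with group
$\Gal(k_0/F_0)$, where $F_0=F\cap k_0$. So $H$ is a normal subgroup. If it is
proper, it is contained in $\{\pm1\}$.

Assume that this is the case. We have $(F')^H=F'\cap Fk_0=FF_0'$, where
$F_0'\subset k_0$ is Galois over $F_0$ with group $\mathrm{Sp}_{2g}(\F_p)/H$. A
Sylow $p$-subgroup $Q$ of $\mathrm{Sp}_{2g}(\F_p)$ meets $H$ trivially, so it
acts faithfully on $F_0'$. Hence $F'/(F')^Q$ is the base change of
$F_0'/(F_0')^Q$. The degree of $(F')^Q/F$ is prime to $p$, and $F_0'$ has
transcendence degree $3g-3-e$. This contradicts Theorem~\ref{thm:FKW}.
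\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $e>0$. Let $x$ be a conjugate of $y$ over $k_0$ that is independent
of $y$, and put $k_1=\overline{k_0(x)}$. Then $y$ is a generic point of $B$ over
$k_1$. Its moduli space is stably birational to that of $x$, which is defined
over $k_1$. Such an equivalence exists over a finite extension of $k_1(y)$.
Spreading it out, we find a smooth dense open $B^\circ\subset B_{k_1}$ over which
the universal family of curves has constant type.

The curves near $\CC_0$ fill a ball in a smooth chart of the moduli stack. By
Baire's theorem, this ball contains a point that is generic over $\Qb$. So there
is an embedding of $F$ in $k$ for which $C_y$ is near $\CC_0$. Extend it to
$k_1(y)$. We obtain a family of constant type over $B^\circ_k$ with a fiber near
$\CC_0$. By Lemma~\ref{lem:big}, its monodromy group is
$\mathrm{Sp}_{2g}(\F_p)$, which is transitive on nonzero vectors. This
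contradicts Theorem~\ref{thm:monodromy}. Hence $e=0$.

Now let $x$ be any generic point, and suppose that its equivalence class is
uncountable. The class then contains a point $x'$ that is not algebraic over
$\Qb(x)$. Since $\trdeg\Qb(x')\le\trdeg\Qb(x)$, the point $x$ is not algebraic
over $\Qb(x')$. Let $x''$ be a conjugate of $x$ over $\Qb(x')$ that is
independent of $x$. Then $x''$ is generic, $x''\sim x'\sim x$, and $x''$ is not
algebraic over $\Qb(x)$. This contradicts $e=0$, and proves (i).

Finally, suppose that the moduli space of $x$ is stably birational to a variety
defined over a field of transcendence degree less than $3g-3$. Then $x$ has
uncountably many conjugates over this field, and they are all equivalent. So
(ii) follows from (i).
\end{proof}

\appendix
\section{Auxiliary proofs}\label{sec:app}

\subsection{Proof of Proposition~\ref{prop:fermat}}\label{app:fermat}
Let $\Phi$ be the Fermat curve of degree $m=q-1$ over the Witt ring
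$W(\overline\F_p)\subset\OO_k$. It is smooth, of genus $g_\Phi=(q-2)(q-3)/2$. We
recall the action of $\mu_m^3/\mu_m$ on its first cohomology. The characters
that occur are the triples $(a,b,c)$ of nonzero residues modulo $m$ with sum
zero, and each occurs once. Let $\langle a\rangle\in\{1,\dots,m-1\}$ represent
$a$. The character $(a,b,c)$ occurs in the holomorphic forms if and only if
$\langle a\rangle+\langle b\rangle<m$; otherwise its opposite does.

As $p\nmid m$, the $p$-divisible group of the Jacobian splits into factors
indexed by the orbits of characters under multiplication by $p$. The height of a
factor is the size of the orbit, and its dimension is the number of holomorphic
characters in the orbit. Multiplication by $p$ rotates the $h$ digits of
$\langle a\rangle$ in base $p$.

Take $b=p-1$ and $a=1+\sum_{i\in I}p^i$, where $I\subset\{2,\dots,h-1\}$. These
give $2^{h-2}\ge N$ distinct orbits of size $h$. The addition of $a$ and $b$
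involves exactly one carry, so $\langle p^ia\rangle+\langle p^ib\rangle>m$ for
exactly one $i$ modulo $h$. The opposite orbits therefore give factors of height
$h$ and dimension $1$, with an action of $W(\F_q)$. Because of this action, the
\'etale quotient of such a factor has height $0$ or $h$, so the factor is
connected. It is thus a Lubin--Tate group for $W(\F_q)$, and over
$W(\overline\F_p)$ it is isomorphic to $G$ \cite{Lu,LT}.

The pair $(a,b)=(1,p)$ involves no carry. The opposite orbit gives a nonzero
factor of dimension $0$, which is \'etale. So $\Phi$ has properties (i) and
(ii).

Both properties pass to any smooth cover of $\Phi$ of degree prime to $p$, since
the $p$-divisible group of $\Phi$ is a direct factor of that of the cover. For
odd $p$, double covers branched along $2s$ disjoint sections have genus
$2g_\Phi-1+s$, for any $s\ge1$. For $p=2$, cyclic triple covers branched along
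$s$ disjoint sections have genus $3g_\Phi-2+s$, for any $s\ge2$. This gives
every $g\ge3g_\Phi=g_0(p)$.\qed

\subsection{Proof of Lemma~\ref{lem:nc}}\label{app:nc}
We construct $\lambda$ degree by degree. Suppose that the series
$f_m-_G\Nm\lambda$ have no terms of degree less than $l$, and let $e_m$ be their
parts of degree $l$. These are invariant polynomials with coefficients in
$\OO_k$, and $e_{m+m'}(X\oplus X')=e_m(X)+e_{m'}(X')$.

For $m\ge l$, the products of traces of cyclic words of total length $l$ form a
basis of the invariants of degree $l$ over $k$ \cite{Pr}. Adding zero blocks
shows that the expansion of $e_m$ does not depend on $m$. The identity
$e_{2m}(X\oplus X)=2e_m(X)$ excludes products of two or more traces. Thus
$e_m=\sum_wc_w\tr w$, where $w$ runs over the cyclic words of length $l$, and
$c_w\in k$.

We check that $c_w\in\OO_k$. Write $w$ as a power of a primitive word
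$X_{i_1}\cdots X_{i_m}$. Let $X_i$ be the sum of the elementary $m\times m$
matrices $E_{a,a+1}$ over the $a\in\Z/m$ with $i_a=i$. At this point $\tr w=1$,
while every other cyclic word of length $l$ has trace $0$. Hence
$c_w=e_m(X)\in\OO_k$.

Replacing $\lambda$ by $\lambda+\sum_wc_ww$ removes the terms of degree $l$, and
the induction continues.\qed

\begin{thebibliography}{FKW}

\bibitem[Ber]{Ber} V.~Berkovich.
\emph{Spectral theory and analytic geometry over non-Archimedean fields}.
Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[BHH]{BHH} I.~Biswas, A.~Hogadi, and Y.~Holla.
The Brauer group of desingularization of moduli spaces of vector bundles over a
curve. arXiv:1109.4886.

\bibitem[BY]{BY} H.~Boden and K.~Yokogawa.
Rationality of moduli spaces of parabolic bundles.
\emph{J. London Math. Soc.} 59, 1999.

\bibitem[FKW]{FKW} B.~Farb, M.~Kisin, and J.~Wolfson.
The essential dimension of congruence covers.
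\emph{Compos. Math.} 157, 2021. arXiv:1901.09013.

\bibitem[FST]{FST} C.~Felisetti, A.~Szenes, and O.~Trapeznikova.
Parabolic bundles and the intersection cohomology of moduli spaces of vector
bundles on curves. arXiv preprint, 2025.

\bibitem[Kap]{Kap} M.~Kapranov.
Noncommutative geometry based on commutator expansions.
\emph{J. Reine Angew. Math.} 505, 1998.

\bibitem[KS]{KS} A.~King and A.~Schofield.
Rationality of moduli of vector bundles on curves.
\emph{Indag. Math.} 10, 1999.

\bibitem[Ko95]{Ko95} J.~Koll\'ar.
Nonrational hypersurfaces. \emph{J. Amer. Math. Soc.} 8, 1995.

\bibitem[Ko04]{Ko04} J.~Koll\'ar.
Specialization of zero cycles. \emph{Publ. Res. Inst. Math. Sci.} 40, 2004.

\bibitem[KP]{KP} A.~Kouvidakis and T.~Pantev.
The automorphism group of the moduli space of semi stable vector bundles.
\emph{Math. Ann.} 302, 1995.

\bibitem[La]{La} A.~Langer.
Moduli spaces of sheaves in mixed characteristic.
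\emph{Duke Math. J.} 124, 2004.

\bibitem[Lu]{Lu} J.~Lubin.
One-parameter formal Lie groups over $\mathfrak p$-adic integer rings.
\emph{Ann. of Math.} 80, 1964.

\bibitem[LT]{LT} J.~Lubin and J.~Tate.
Formal complex multiplication in local fields. \emph{Ann. of Math.} 81, 1965.

\bibitem[NR]{NR} M.~S. Narasimhan and S.~Ramanan.
Moduli of vector bundles on a compact Riemann surface.
\emph{Ann. of Math.} 89, 1969.

\bibitem[Oe]{Oe} J.~Oesterl\'e.
Nombres de Tamagawa et groupes unipotents en caract\'eristique $p$.
\emph{Invent. Math.} 78, 1984.

\bibitem[PT]{PT} A.~Polishchuk and J.~Tu.
DG-resolutions of NC-smooth thickenings and NC-Fourier--Mukai transforms.
arXiv:1308.4244.

\bibitem[Pr]{Pr} C.~Procesi.
The invariant theory of $n\times n$ matrices. \emph{Adv. Math.} 19, 1976.

\bibitem[RG]{RG} M.~Raynaud and L.~Gruson.
Crit\`eres de platitude et de projectivit\'e. \emph{Invent. Math.} 13, 1971.

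\bibitem[Sa]{Sa} D.~Saltman.
Division algebras over discrete valued fields. \emph{Comm. Algebra} 8, 1980.

\bibitem[Sch]{Sch} S.~Schreieder.
Variation of stable birational types in positive characteristic.
arXiv:1903.06143.

\bibitem[Sh]{Sh} E.~Shinder, with an appendix by C.~Voisin.
Variation of stable birational types of hypersurfaces. arXiv:1903.02111.

\bibitem[ST]{ST} E.~Sink and J.~Tevelev.
Noncommutative resolution of $SU_C(2)$. arXiv:2405.08891.

\bibitem[To]{To} B.~Totaro.
Hypersurfaces that are not stably rational.
\emph{J. Amer. Math. Soc.} 29, 2016.

\bibitem[Vo]{Vo} C.~Voisin.
On the stable birational type of Fano threefolds. arXiv:2611.14417.

\end{thebibliography}
\end{document}
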